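\documentclass{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}[section]
\newtheorem{dfn}[lmm]{Definition}
\newtheorem{cor}[lmm]{Corollary}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hT}{\widehat{\mathbb{T}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\negl}{\mathrm{neg}}
\newcommand{\pf}{\par\noindent{\bf Proof:} }

\title{Polynomial relaxation time for the flux loops\\
of the Ising gauge theory and of the four-dimensional toric code\\
at every subcritical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The excitations of the three-dimensional Ising gauge theory and of the
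four-dimensional toric code are closed loops, which a Glauber dynamics deforms
one plaquette at a time. We prove that on a torus of side $L$, in any dimension
$d \geq 3$ and at every temperature below the critical one, these loops reach
equilibrium in a time polynomial in $L$, whatever the initial configuration.
It follows that the single qubit Davies dynamics of the four-dimensional toric
code brings any state, in polynomial time, close to a Gibbs state within a
logical sector, where it stays for an exponentially long time. From the
maximally mixed state it prepares the Gibbs state itself. Earlier convergence
results required either global updates, or updates of growing blocks together
with a very low temperature and a ground state as initial condition. The
dynamics is not monotone. We use instead block flows between restricted
ensembles, along which a long loop is cut into a bounded number of arcs and
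reassembled until it shows a local defect.
\par\bigskip\noindent
{\it MSC 2020:} primary: 82C20; secondary: 60J27, 60K35, 81P73.
\par\smallskip\noindent
{\it Keywords:} Glauber dynamics, lattice gauge theory, toric code,
relaxation time, block flows, metastability.
\end{abstract}

\section{Model and results}

\subsection{Glauber dynamics for flux loops}

Let $d \geq 3$ and $L \geq 3$, and let $E$ be the edge set of the torus
$\T = (\Z / L\Z)^d$. Subsets of $E$ are added modulo two, and $\partial p$ is
the set of the four edges of a plaquette $p$. Put a spin $g_p = \pm 1$ on each
plaquette and consider Wegner's Hamiltonian \cite{Weg}
$$
    H(g) = - \sum_{e \in E} \ \prod_{p \,:\, e \in \partial p} g_p .
$$
For $d = 3$ this is the Ising gauge theory on the dual lattice. The edges at
which the product is negative form the {\it flux}, or {\it syndrome}, $\eta$
of $g$, and $H(g) = 2|\eta| - |E|$. The possible fluxes form the vector space
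$\Omega$ spanned by the sets $\partial p$. At inverse temperature $\beta$ the
law of the flux is
$$
    \mu(\eta) = \frac{x^{|\eta|}}{\sum_{\eta' \in \Omega} x^{|\eta'|}},
    \qquad \eta \in \Omega, \qquad x = e^{-2\beta}.
$$
The critical point is given by duality: $e^{-2\beta_c} = \tanh J_c$, where
$J_c$ is the critical coupling of the nearest neighbour Ising model on $\Z^d$.

Flipping $g_p$ adds $\partial p$ to the flux. We therefore study the Markov
process on $\Omega$ with generator
$$
    (\mathcal{L} f)(\eta) = \sum_p w(\eta, \eta + \partial p)
    \bigl[ f(\eta + \partial p) - f(\eta) \bigr].
$$
The rates are required to be reversible for $\mu$ and to be at least some
$w_{\min} > 0$ that does not depend on $L$. The fluxes of the Metropolis and
heat bath spin dynamics are of this kind. We write $t_{\rm rel}$ for the
inverse spectral gap of $\mathcal{L}$. We write $t_{\rm mix}$ for the first
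time at which, from every starting point, the law of the process is within
total variation distance $1/e$ of $\mu$.

\subsection{Relaxation issues}

At low temperature the spin dynamics needs an exponentially long time to mix,
because a change of topological sector requires a flux loop of length of order
$L$ (see \cite{SPKL, Mal}). The same barrier makes the four-dimensional toric
code a self-correcting quantum memory \cite{DKLP, AHHH}. The flux does not
record the sector, so that two questions remain:
i) are the sectors the only long lived states, or can a tangle of long loops
survive for more than a polynomial time?
ii) can a local dynamics produce the memory states efficiently?

In dimension two the loops are the contours of the Ising model, and the
counterpart of the first question is the polynomial mixing problem with plus
boundary conditions. After the bounds of Martinelli \cite{Mar}, of Martinelli
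and Toninelli \cite{MT} and of Lubetzky, Martinelli, Sly and Toninelli
\cite{LMST}, it was recently solved by Ganguly and Gheissari \cite{GG}. All
these proofs use the monotonicity of the Ising dynamics. For $d \geq 3$ a loop
has no inside, and no such order is available.

The closest result for $d \geq 3$ is due to Bergamaschi, Gheissari and Liu
\cite{BGL}. For a class of codes that contains the four-dimensional toric code,
they prove convergence within a logical sector in polylogarithmic time. Their
temperature is sufficiently low, their initial state is a ground state, and
their dynamics is a modified one, which resamples blocks of polylogarithmic
size. They leave the single site dynamics as an open problem. Hangleiter, Ju
and Vazirani \cite{HJV} sample the Gibbs state of this code with global cluster
updates. As far as we know, no polynomial bound on $t_{\rm rel}$ or
$t_{\rm mix}$ was available for any $d \geq 3$ and any finite
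$\beta > \beta_c$.

\subsection{Polynomial relaxation}

\begin{thm}\label{main}
For any $d \geq 3$ and $\beta > \beta_c$ there is
$C = C(d, \beta, w_{\min})$ such that, for all $L \geq 3$,
$$
    t_{\rm rel} \leq L^C \qquad\hbox{and}\qquad t_{\rm mix} \leq L^C .
$$
\end{thm}

\par\noindent{\bf Comments:}
\begin{itemize}
\item[i.] The initial flux may be dense and may wind around the torus.
    For $d = 3$ the theorem says that the joint law of all the contractible
    Wilson loops relaxes in polynomial time in the whole deconfined phase.
\item[ii.] Our exponent is not explicit. The heuristics of motion by curvature
    suggests that a loop of diameter $L$ lives for a time of order $L^2$, so
    that some power of $L$ should be necessary.
\item[iii.] The method comes from the work of Gaudilli\`ere, Milanesi and Vares
    \cite{GMV} on the metastable planar Ising model. They bound relaxation
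    times with {\it block flows}: random paths that go through a sequence of
    milestones, each obtained by resampling a block that may depend on the
    configuration, the contours that leave the block being frozen. Here a
    milestone is a family of frozen contours, with all the rest at equilibrium.
    What we add is a way of moving the frozen contours at polynomial cost.
    We permute a bounded number of their arcs, and we end the flow at the
    first local defect instead of running it to equilibrium.
\end{itemize}

For the toric code, take $d = 4$, put a qubit on each plaquette and set
$$
    \mathsf{H} = - \sum_e A_e - \sum_{q} B_q, \qquad
    A_e = \prod_{p \,:\, e \in \partial p} X_p, \qquad
    B_q = \prod_{p \subset q} Z_p ,
$$
where $q$ runs over the three-dimensional cubes. The negative eigenvalues of
the commuting checks $A_e$ and $B_q$ form a syndrome $s$, made of one flux on
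$\T$ and one on the dual torus. In the Gibbs state $\varrho_\beta$ it has law
$\pi = \mu \otimes \mu$. The code space, which is that of the empty syndrome,
has dimension $64$. The Davies dynamics \cite{Dav, AHHH} is
$$
    \dot\varrho_t = \sum_Q \sum_\varepsilon a(\varepsilon) \Bigl(
        Q_\varepsilon \varrho_t Q_\varepsilon^\dagger
        - \tfrac12 \bigl\{ Q_\varepsilon^\dagger Q_\varepsilon, \varrho_t \bigr\}
    \Bigr).
$$
Here $Q$ runs over the $X_p$ and the $Z_p$, the operator $Q_\varepsilon$ is the
part of $Q$ that raises the energy by $\varepsilon$, and the rates
$a(\varepsilon) = e^{-\beta\varepsilon} a(-\varepsilon) > 0$ do not depend
on $L$.

For each $s$ fix a Pauli operator $D_s$ that creates the syndrome $s$. If all
the connected components of the two fluxes have fewer than $L$ edges, we require
it to be built in the usual way: lift each component to the infinite lattice,
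write it as the boundary of a finite set of plaquettes, and apply $Z$
(respectively $X$) to the projection of each of these plaquettes. The map
$\phi \otimes |s\rangle \mapsto D_s \phi$ identifies the Hilbert space with the
tensor product of the code space and of a syndrome register. Following
\cite{BGL}, a state $\psi \otimes \pi$ is called a
{\it Gibbs state within a logical sector}.

\begin{cor}\label{code}
Let $d = 4$ and $\beta > \beta_c$. There are $c, C > 0$ such that, for $L$
large enough and any initial state $\varrho_0$, one can find a state $\psi$ on
the code space with
$$
    \| \varrho_t - \psi \otimes \pi \|_1 \leq e^{-cL},
    \qquad L^C \leq t \leq e^{cL}.
$$
If $\varrho_0$ is the maximally mixed state of the whole space or of the code
space, then $\|\varrho_t - \varrho_\beta\|_1 \leq e^{-L}$ for all $t \geq L^C$.
\end{cor}

This answers both questions. When $\varrho_0$ is a pure code state we do not
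prove that $\psi$ is close to it, nor that a polylogarithmic time is enough.
These two parts of the problem raised in \cite{BGL} are not settled here.

Section~\ref{tools} collects the equilibrium results that we use and reduces
Theorem~\ref{main} to two hypotheses. The first one bounds the weight that a
slow mode can give to local defects, and is proved in Section~\ref{defects}.
The second one provides the block flows, and is proved in Section~\ref{flows}.
Section~\ref{final} contains the proofs of Theorem~\ref{main} and
Corollary~\ref{code}. From here on $d \geq 3$ and $\beta > \beta_c$ are fixed.
The positive constants $c$ and $C$ may change from line to line. They depend on
$d$ and $\beta$ only, and also on the rates in Section~\ref{final}. Distances
are graph distances unless stated otherwise.

\section{Tools, notation and strategy}\label{tools}

\subsection{Contours and line tension}

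For a set of edges $\zeta$ we write $\partial\zeta$ for the set of its vertices
of odd degree, and we call $\zeta$ {\it even} if $\partial\zeta = \emptyset$.
To split even sets into loops we expand the vertices as in \cite{Fis}. Replace
each $v \in \T$ by a path $v_1, \dots, v_{2d}$ of {\it auxiliary} edges, and
attach to $v_i$ the edge that leaves $v$ in the $i$-th direction. In the
resulting graph $\hT$ all degrees are at most three. An even $\eta \subset E$
extends in a unique way to an even subgraph of $\hT$, which is a union of
vertex-disjoint cycles. These cycles are the {\it contours} of $\eta$.

Seen in $\T$, a contour is a closed walk with no repeated edge. Whether two
edges at $v$ follow each other on a contour depends only on the edges of $\eta$
at $v$. An {\it arc} is a nonempty sequence of consecutive edges of a contour,
in either orientation. Lengths and cardinalities never count auxiliary edges.
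The {\it displacement} of a walk is the sum in $\Z^d$ of its steps. A contour
of length less than $L$ has zero displacement and belongs to $\Omega$. Any
contour that belongs to $\Omega$ has its displacement in $2L\Z^d$, since each
$\partial p$ crosses each coordinate cut of $\T$ an even number of times.

For a subgraph $G$ of $\hT$ and a set of vertices $A$ let
$$
    Z_G^A = \sum_{\zeta \subset G,\ \partial\zeta = A} x^{|\zeta|},
    \qquad Z_G = Z_G^\emptyset ,
$$
and let $\mu_G(\zeta) = x^{|\zeta|} / Z_G$ for even $\zeta \subset G$. By the
high temperature expansion, $Z_G^A / Z_G = \langle \sigma_A \rangle_G$. The
right-hand side refers to the free Ising model on $G$, with the auxiliary edges
contracted and with the coupling $J < J_c$ given by $\tanh J = x$. In particular,
\begin{equation}\label{delete}
    \hbox{deleting one edge of $G$ divides $Z_G$ by a factor between $1$ and $2$.}
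\end{equation}
By Griffiths' inequalities, $\langle \sigma_A \rangle_G$ increases with $G$ and
$\langle \sigma_A \sigma_B \rangle_G \geq
\langle \sigma_A \rangle_G \langle \sigma_B \rangle_G$.

The {\it line tension} $\tau$ is the inverse correlation length of this Ising
model on $\Z^d$. It is a norm on $\mathbb{R}^d$ \cite{ABF}, its unit ball is
strictly convex, and
\begin{equation}\label{twopoint}
    e^{-(1 + o(1))\tau(z)} \leq \langle \sigma_0 \sigma_z \rangle_{\Z^d}
    \leq e^{-\tau(z)},
\end{equation}
where $o(1)$ vanishes as $z \to \infty$ (see \cite{CIV}, Section~1).
We need two consequences. First, for each $\delta > 0$ there is $R$ such that
\begin{equation}\label{segment}
    \langle \sigma_u \sigma_v \rangle_T \geq R^{-1} e^{-(1 + \delta)\tau(v - u)}
\end{equation}
whenever the edge set $T$ contains all the edges within distance $R$ of the
segment $[u, v]$. To see this, apply Griffiths' inequality to lattice points
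placed along the segment at a large fixed spacing, and approximate each factor
in a large fixed ball. Second, write $\hat z = z / \tau(z)$ for the
{\it direction} of $z \neq 0$. By strict convexity and compactness there is
$\kappa \in (0, 1]$ such that $\tau(\hat y - \hat z) \geq 1/8$ implies
$\tau(\hat y + \hat z) \leq 2 - \kappa$. For such $y$ and $z$,
\begin{align}
    \tau(y) + \tau(z) - \tau(y + z)
        &\geq \kappa \min\{\tau(y), \tau(z)\}, \label{convex1} \\
    \tau(y) + \tau(z - y) - \tau(z)
        &\geq \kappa\, \tau(y). \label{convex2}
\end{align}
The first bound follows from the triangle inequality. For the second one take
a linear form $h \leq \tau$ with $h(z) = \tau(z)$. Then
$h(\hat y) \leq 1 - \kappa$ and $\tau(z - y) \geq \tau(z) - h(y)$.

Let $\phi_G$ be the free random-cluster measure of the Ising model on $G$. Its
edge parameter is $2x / (1 + x)$, and auxiliary edges are always open.
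Throughout, $\xi$ is an independent random subset of $E$ that contains each edge
independently with probability $x$. We use the following three results.
\begin{itemize}
\item[i.] If $\zeta$ has law $\mu_G$, then $\omega = \zeta \cup (\xi \cap G)$
    has law $\phi_G$. Given $\omega$, the set $\zeta$ is uniform among the even
    subgraphs of $\omega$ \cite{GrJ}.
\item[ii.] For couplings at most $J$, the probability that the centre of a
    wired box of radius $r$ is connected to its boundary is at most $Ce^{-cr}$
    \cite{DRT}.
\item[iii.] On any graph, the relaxation time of the single edge dynamics of
    this random-cluster model is bounded by a universal polynomial in the size
    of the graph \cite{GuJ}. Thus, for all $G$ and all functions $F$,
    \begin{equation}\label{guo}
        \Var_{\phi_G}(F) \leq L^C \sum_{e \in E}
        \phi_G\Bigl( \bigl(F(\omega) - F(\omega \setminus e)\bigr)^2 \Bigr).
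    \end{equation}
\end{itemize}
By the usual block argument, ii gives exponential tails for the cluster size
under $\phi_{\hT}$, uniformly in $L$: a cluster with $m$ edges crosses a
connected family of order $m$ annuli of a large fixed size, and each annulus is
crossed with small probability given the edges outside it. Under $\phi_{\hT}$
each edge is open with conditional probability at least $x$. Hence, by i and
the comparison between boundary conditions, $\phi_{\hT}$ dominates the law of
$\zeta \cup \xi$ when $\zeta$ has law $\mu_G$. So, for all $G$ and $v \in \T$,
\begin{equation}\label{tail}
    \mathbb{P}\bigl( \hbox{the component of $v$ in $\zeta \cup \xi \subset E$
    has at least $m$ edges} \bigr) \leq C e^{-cm}.
\end{equation}

For an even $\Delta \subset E$ let $\hT \setminus \Delta$ be the graph obtained
by deleting the vertices of its contours, and define its {\it weight}
$$
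    q(\Delta) = x^{|\Delta|} Z_{\hT \setminus \Delta} / Z_{\hT}.
$$

\begin{lmm}\label{local}
There is a function $\Phi$ with $|\Phi| \leq C$ such that
$\ln q(\Delta) = \sum_u \Phi(\Delta - u)$, where $u$ runs over the vertices of
$\Delta$ in $\T$ and $\Delta - u$ is the translate of $\Delta$ by $-u$.
Moreover $|\Phi(\Delta) - \Phi(\Delta')| \leq Ce^{-cr}$ if $\Delta$ and
$\Delta'$ agree within distance $r$ of the origin.
\end{lmm}

\pf Differentiation with respect to the coupling gives
$$
    \ln Z_G = \sum_{\{a, b\} \in G \cap E} \int_0^J
    \bigl( \langle \sigma_a \sigma_b \rangle_{G, J'} - \tanh J' \bigr)\, dJ'.
$$
Thus $\ln q(\Delta) = \sum_{e \in E} \varphi_e(\Delta)$, where
$\varphi_e(\Delta)$ is $\mathbf{1}_{e \in \Delta} \ln x$, plus the term of $e$
for $G = \hT \setminus \Delta$ if there is one, minus its term for $G = \hT$.
These functions are bounded, commute with translations and vanish at
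$\Delta = \emptyset$.

The correlation in the integral is the random-cluster probability that $a$ and
$b$ are connected. Let $B$ be the ball of radius $r$ around $e$. Conditioning on
the clusters that reach the boundary of $B$ and using ii, we see that this
probability lies between its value for $G \cap B$ and that value plus
$Ce^{-cr}$. Hence $|\varphi_e(\Delta) - \varphi_e(\Delta')| \leq Ce^{-cr}$ if
$\Delta$ and $\Delta'$ agree within distance $r$ of $e$. In particular
$\varphi_e(\Delta)$ is exponentially small in the distance from $e$ to $\Delta$.

Share each $\varphi_e(\Delta)$ equally among the vertices of $\Delta$ that are
nearest to $e$, and let $\Phi(\Delta - u)$ be the total received by $u$. The
edges at distance more than $r/3$ from $u$ contribute at most $Ce^{-cr}$. For
the other edges, the fraction that goes to $u$ is determined by $\Delta$ within
distance $r$ of $u$. Both bounds follow. \qed

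\subsection{Slow modes and thin blocks}\label{thin}

With $\|\cdot\|$ the norm of $L^2(\mu)$, set
$\mathcal{D}(f) = \sum_p \| f(\cdot + \partial p) - f \|^2$. Our aim is to find
$C$ such that
\begin{equation}\label{poincare}
    \Var_\mu(f) \leq L^C \mathcal{D}(f)
    \qquad\hbox{for all $L \geq 3$ and $f : \Omega \to \mathbb{R}$.}
\end{equation}
Call a quantity {\it negligible}, and denote it by $\negl$, if it is $O(L^{-k})$
for every $k$. If \eqref{poincare} fails for every $C$, then along some sequence
$L \to \infty$ there are functions $f = f_L$ with
\begin{equation}\label{slow}
    \mu(f) = 0, \qquad \mu(f^2) = 1, \qquad \mathcal{D}(f) = \negl .
\end{equation}
We fix such a sequence until the end of Section~\ref{flows}, and we consider the
probability measure $\nu = f^2 \mu$. It is locally stationary in the spirit of
\cite{LMRRW}, where it is observed that such measures are nearly Gibbs in small
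regions. The regions that we need are long and thin.

\begin{lmm}\label{block}
Fix $k > 0$. Uniformly in the even sets $\chi$ with $|\chi| \leq k \ln L$, the
norm $\|f(\cdot + \chi) - f\|$ is negligible. Uniformly in $T \subset E$ with
$|T| \leq k \ln L$ and in $\varphi : \Omega \to [0, 1]$,
$$
    \nu(\varphi) \leq \max_\eta \mu(\varphi \mid \eta \setminus T) + \negl .
$$
\end{lmm}

\pf Let $m = |\chi| < L$. Each contour of $\chi$ has zero displacement. It can
therefore be erased by exchanging consecutive steps and cancelling consecutive
opposite steps. This gives a canonical path
$\chi = \chi_0, \chi_1, \dots, \emptyset$ of at most $m^2$ plaquette moves with
$|\chi_i| \leq m$. Since $\mu(\eta) \leq x^{-m} \mu(\eta + \chi_i)$,
$$
    \|f(\cdot + \chi) - f\| \leq m^2 x^{-m/2} \mathcal{D}(f)^{1/2} = \negl .
$$
Let $f_T = \mu(f \mid \eta \setminus T)$. The difference $f_T(\eta) - f(\eta)$
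is a convex combination of the $f(\eta + \chi) - f(\eta)$, over at most
$2^{|T|}$ even sets $\chi \subset T$. So $\|f_T - f\|$ is negligible, and so is
$\mu(|f^2 - f_T^2|) \leq 2\|f_T - f\|$. Finally
$\mu(f_T^2 \varphi) = \mu\bigl(f_T^2\, \mu(\varphi \mid \eta \setminus T)\bigr)$
and $\mu(f_T^2) \leq 1$. \qed

\begin{lmm}\label{tubes}
For each $\delta > 0$ there is $R$ with the following property. Given
$u \in \Z^d$ and $m \geq 1$, there are at most $e^{\delta m}$ connected sets of
at most $Rm$ edges, called {\em tubes}, such that every walk of length at most
$m$ from $u$ lies in one of them.
\end{lmm}

\pf Tile $\Z^d$ by cubes of side $r$, extend the walk to length $m$, and record
its cube every $r$ steps. There are at most $3^{dm/r}$ records, which is at most
$e^{\delta m}$ for large $r$. The tube of a record consists of the edges within
distance $r$ of its cubes. \qed

\subsection{Restricted ensembles}

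Let $M$ be a large parameter and set
$$
    n = \lceil M \ln L \rceil, \qquad N = 6n .
$$
All that follows holds for $M$ large enough and then $L$ large enough.
{\it The constants $c$ and $C$ do not depend on $M$}; negligible terms may.

A contour is {\it short} if its length is at most $N$, and {\it long} otherwise.
For $\Delta \in \Omega$ let $\cR_\Delta \subset \Omega$ be the set of the fluxes
$\Delta \cup \zeta$, where $\zeta$ is an even subgraph of
$\hT \setminus \Delta$ with short contours only. The contours of such a flux are
those of $\Delta$ and those of $\zeta$. By \eqref{tail}, under any $\mu_G$ all
contours are short with probability $1 - o(1)$. Hence, uniformly in $\Delta$,
\begin{equation}\label{weight}
    \mu(\cR_\Delta) = (1 + o(1))\, q(\Delta),
    \qquad\hbox{and in particular}\qquad \mu(\cR_\emptyset) \to 1 .
\end{equation}
Our milestones will be the restricted ensembles $\mu(\cdot \mid \cR_\Delta)$.
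We write $f_\Delta = \mu(f \mid \cR_\Delta)$.

Let $\theta(\eta)$ be the probability that the union of $\xi$ and of the short
contours of $\eta$ has a connected component with more than $N$ edges. Let
$\mathcal{C}$ be the family of the even sets that are contained in a connected
set of at most $N$ edges. It has at most $L^d e^{CN}$ members. Therefore, by
Lemma~\ref{block},
\begin{equation}\label{Psi}
    \Psi(\eta) = \sum_{\chi \in \mathcal{C}}
    \bigl( f(\eta + \chi) - f(\eta) \bigr)^2 + \theta(\eta) f(\eta)^2
    \qquad\hbox{satisfies}\qquad \mu(\Psi) = \nu(\theta) + \negl .
\end{equation}

\begin{lmm}\label{milestone}
For all $\Delta \in \Omega$ and all $\Delta' = \Delta + \partial p$,
$$
    \Var(f \mid \cR_\Delta) \leq L^C \mu(\Psi \mid \cR_\Delta), \qquad
    (f_\Delta - f_{\Delta'})^2 \leq
    L^C \bigl[ \mu(\Psi \mid \cR_\Delta) + \mu(\Psi \mid \cR_{\Delta'}) \bigr].
$$
\end{lmm}

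\pf Let $G = \hT \setminus \Delta$, couple $\zeta$ and $\omega$ as in i, and put
$\eta = \Delta \cup \zeta$. Let $S$ be the event that all the contours of
$\zeta$ are short. Set $g(\zeta) = f(\eta)$ on $S$ and $g(\zeta) = 0$ otherwise,
and let $F(\omega) = \E[g \mid \omega]$. We compare cluster updates with single
edge updates, much as in \cite{Ull}. For $e \in \omega$ we have
$F(\omega \setminus e) = \E[g \mid \omega, e \notin \zeta]$, and given $\omega$
the event $e \notin \zeta$ has probability $1/2$ or $1$. Thus
$(F(\omega) - F(\omega \setminus e))^2 \leq \Var(g \mid \omega)$, and
\eqref{guo} gives
$$
    \Var(g) = \Var(F) + \E \Var(g \mid \omega) \leq L^C\, \E \Var(g \mid \omega).
$$
Suppose that all the components of $\omega$ in $\T$ have at most $N$ edges. Then
$S$ holds, and given $\omega$ the restrictions of $\zeta$ to the clusters are
independent. The Efron--Stein inequality gives
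$$
    \Var(g \mid \omega) \leq \sum_{\chi \in \mathcal{C}}
    \E\bigl[ (f(\eta + \chi) - f(\eta))^2 \bigm| \omega \bigr].
$$
For the other $\omega$ we use $\Var(g \mid \omega) \leq \E[g^2 \mid \omega]$.
They contribute at most $\E[\mathbf{1}_S\, \theta(\eta) f(\eta)^2]$ in total.
So $\Var(g) \leq L^C \E[\mathbf{1}_S \Psi(\eta)]$. Since
$\Var(g) \geq \mathbb{P}(S) \Var(g \mid S)$, the first bound follows.

The graphs $\hT \setminus \Delta$ and $\hT \setminus \Delta'$ become the same
graph $G_0$ when we delete all the vertices above the four corners of $p$. Draw
$\zeta$ from $\mu_{G_0}$ conditioned on $S$, and put $\eta = \Delta \cup \zeta$.
By \eqref{delete} and \eqref{tail}, the laws of $\eta$ and of
$\eta + \partial p = \Delta' \cup \zeta$ have densities at most $C$ with respect
to $\mu(\cdot \mid \cR_\Delta)$ and $\mu(\cdot \mid \cR_{\Delta'})$. Now take
expectations in
$$
    (f_\Delta - f_{\Delta'})^2 \leq 3 \bigl( f_\Delta - f(\eta) \bigr)^2
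    + 3 \bigl( f(\eta) - f(\eta + \partial p) \bigr)^2
    + 3 \bigl( f(\eta + \partial p) - f_{\Delta'} \bigr)^2
$$
and use the first bound, together with $\partial p \in \mathcal{C}$. \qed

\subsection{Local defects and block flows}

Sets of diameter $O(\ln L)$ in $\T$ are identified with their lifts to $\Z^d$.

\begin{dfn}
Given $\lambda > 0$, an arc of length $m$ and displacement $z$ is {\em slow} if
$\tau(z) < \lambda m$. An {\em $s$-shortcut} is a family of at most $4d + 10$
edge-disjoint arcs of length at most $N$, from $u_i$ to $v_i$, which lie in a
common ball of radius $N$ and whose endpoints can be matched in new pairs
$\{u_i', v_i'\}$ with
$$
    \sum_i \tau(v_i' - u_i') \leq \sum_i \tau(v_i - u_i) - s .
$$
\end{dfn}

\noindent{\bf Hypothesis $(\cH_1)$:}
{\it There is $\lambda \in (0, 1]$, independent of $M$, such that uniformly in
$s \geq 1$
\begin{align}
    \nu\bigl( \hbox{there is a slow arc with length in $[s, N]$} \bigr)
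        &\leq L^{d+1} e^{-\lambda s} + \negl, \label{H1a} \\
    \nu\bigl( \hbox{there is an $s$-shortcut} \bigr)
        &\leq L^{d+1} e^{-s} + \negl, \label{H1b} \\
    \nu(\theta) &\leq L^{d+1} e^{-\lambda N} + \negl . \label{H1c}
\end{align}}

Given this $\lambda$, we fix a smaller scale $\ell = \lceil M_0 \ln L \rceil$.
The constant $M_0 = M_0(d, \beta)$ is such that
$L^{d+1} e^{-\lambda\ell} \to 0$ and such that the error $Ce^{-c\ell}$ of
Lemma~\ref{local} is at most $L^{-d}$. Note that a factor $e^{C\ell}$ is at most
$L^{C'}$ with $C'$ independent of $M$, and that $n / \ell$ is as large as we
wish. We call $\Gamma \in \Omega$ {\it regular} if it is nonempty, all its
contours are long, and it has neither an $\ell$-shortcut nor a slow arc with
length in $[\ell, N]$.

\medskip\noindent{\bf Hypothesis $(\cH_2)$:}
{\it With each regular $\Gamma$ one can associate a sequence
$\Gamma = \Delta_0, \dots, \Delta_{j_*}$ in $\Omega$, with $j_* \leq L^C$, in
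such a way that
\begin{itemize}
\item[a)] each $\Delta_j + \Delta_{j+1}$ is empty or is the boundary of a
    plaquette;
\item[b)] $q(\Delta_j) \geq L^{-C} q(\Gamma)$ for all $j$;
\item[c)] each $\eta \in \Omega$ belongs to $\cR_{\Delta_j}$ for at most $L^C$
    pairs $(\Gamma, j)$;
\item[d)] $\Delta_{j_*}$ has a $cn$-shortcut.
\end{itemize}}

The congestion of these flows is a power of $L$ that does not depend on $M$,
whereas the defect at which they end has weight about $L^{-cM}$. This is the
balance that the next proof uses.

\begin{lmm}\label{reduction}
If $(\cH_1)$ and $(\cH_2)$ hold, then $\Var_\mu(f) \to 0$.
\end{lmm}

\pf Let $\Gamma$ be regular. By a), Lemma~\ref{milestone} and the
Cauchy--Schwarz inequality,
$$
    \mu(f^2 \mid \cR_\Gamma) = f_\Gamma^2 + \Var(f \mid \cR_\Gamma)
    \leq 2 \mu\bigl(f^2 \bigm| \cR_{\Delta_{j_*}}\bigr)
    + L^C \sum_{j \leq j_*} \mu\bigl(\Psi \bigm| \cR_{\Delta_j}\bigr).
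$$
We multiply by $\mu(\cR_\Gamma)$, which is at most $L^C \mu(\cR_{\Delta_j})$ by
b) and \eqref{weight}, and we sum over $\Gamma$. By c) and d), and then by
\eqref{H1b}, \eqref{Psi} and \eqref{H1c},
$$
    \sum_{\Gamma \ {\rm regular}} \nu(\cR_\Gamma)
    \leq L^C \bigl[ \nu(\hbox{there is a $cn$-shortcut}) + \mu(\Psi) \bigr]
    \leq L^C e^{-cn} + \negl .
$$
We fix $M$ so large that this goes to zero. By \eqref{H1a} and \eqref{H1b}, with
$\nu$-probability $1 - o(1)$ a flux $\eta$ has no $\ell$-shortcut and no slow arc
with length in $[\ell, N]$. The union $\Gamma$ of its long contours belongs to
$\Omega$, because short contours do. It is then empty or regular, and
$\eta \in \cR_\Gamma$. Hence $\nu(\cR_\emptyset) \to 1$. Finally
$f_\emptyset^2 \leq 1 / \mu(\cR_\emptyset)$, so that Lemma~\ref{milestone} and
\eqref{weight} give
$$
    \Var_\mu(f) \leq \|f - f_\emptyset\|^2
    \leq L^C \mu(\Psi) + 2 \nu(\cR_\emptyset^c)
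    + 2 f_\emptyset^2\, \mu(\cR_\emptyset^c) \to 0 .
$$
\qed

\section{Upper bounds for local defects}\label{defects}

\subsection{Arcs under arbitrary boundary conditions}

Lemma~\ref{block} calls for estimates that hold whatever the number of lines
that enter the block. The next one is a variant of the random-line inequalities
of \cite{PV, CIV}.

\begin{lmm}\label{arcs}
Let $T \subset E$ have cardinality and diameter $O(\ln L)$. Under
$\mu(\cdot \mid \eta \setminus T)$, the probability that $T$ contains $k$
edge-disjoint arcs, from $u_i$ to $v_i$, is at most
$$
    \frac{C^k \exp\bigl\{ - \sum_i \tau(v_i - u_i) \bigr\}}
         {\bigl\langle \prod_i \sigma_{u_i} \sigma_{v_i} \bigr\rangle_T}\,.
$$
\end{lmm}

\pf Let $G$ consist of $T$ and of all the auxiliary edges above its vertices.
Every even subset of $T$ belongs to $\Omega$. So the restriction $\zeta$ of the
contours to $G$ has conditional law $x^{|\zeta|} / Z_G^A$ on
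$\{\partial\zeta = A\}$, for some $A$ determined by $\eta \setminus T$. All
degrees in $\zeta$ are at most two. Each vertex of $\hT$ lies on exactly one
edge of $E$, so that edge-disjoint arcs are vertex-disjoint paths $\alpha_i$ in
$G$. There are at most $(2d)^{2k}$ choices for their endpoints $a_i$ and $b_i$
in $G$. We fix them and call $B$ their set.

Remove the edges of the $\alpha_i$ from $\zeta$. What remains is a union $\Pi$
of vertex-disjoint paths with $\partial\Pi = A \triangle B$, together with a
union $\zeta'$ of cycles that meet neither $\Pi$ nor the $\alpha_i$. The
$\alpha_i$ meet $\Pi$ in $B$ only. Hence the $\alpha_i$ and $\zeta'$ are
vertex-disjoint subgraphs of the graph $G_\Pi$ obtained from $G$ by deleting the
vertices of $\Pi$ that are not in $B$.

For any subgraph $G'$ of $G$, Griffiths' inequality and \eqref{twopoint} give
$$
    \sum_{\alpha} x^{|\alpha|} Z_{G' \setminus \alpha}
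    \leq Z_{G'}^{\{a_i, b_i\}} \leq e^{-\tau(v_i - u_i)} Z_{G'} ,
$$
where $\alpha$ runs over the paths from $a_i$ to $b_i$ in $G'$, and
$G' \setminus \alpha$ is $G'$ without the vertices of $\alpha$. We sum over
$\zeta'$ and then over $\alpha_k, \dots, \alpha_1$. The total weight of our event
is at most
$$
    e^{-\sum_i \tau(v_i - u_i)} \sum_\Pi x^{|\Pi|} Z_{G_\Pi}.
$$
By \eqref{delete}, $Z_{G_\Pi} \leq 2^{6k} Z_{G \setminus \Pi}$. Finally, by
Griffiths' inequality again,
$$
    \sum_\Pi x^{|\Pi|} Z_{G \setminus \Pi} \leq Z_G^{A \triangle B}
    \leq Z_G^A / \langle \sigma_B \rangle_G ,
$$
and $\langle \sigma_B \rangle_G$ is the denominator of the statement. \qed

\subsection{Slow arcs, shortcuts and chains of short contours}

\begin{lmm}\label{H1}
Hypothesis $(\cH_1)$ holds.
\end{lmm}

\pf Each estimate is a union bound over polynomially many terms. To each term we
apply Lemma~\ref{block}, with its own block $T$ of $O(\ln L)$ edges. The errors
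add up to a negligible quantity, which we omit.

We start with \eqref{H1a}. Fix a large integer $r$ and consider a slow arc of
length $m \leq N$ that starts at $u_0$. Let $u_{i+1}$ be its first point after
$u_i$ at sup-norm distance $r$ from $u_i$, and let $u_k$ be the last point so
defined. An arc has no repeated edge, so that each piece has at most
$b = d(2r + 1)^d$ edges and $m/b - 1 \leq k \leq m$. The distance from $u_0$ to
$u_k$ is at most $C(\lambda m + r)$. Let $T$ be the union of the boxes of radius
$r$ around the $u_i$ and of a shortest path from $u_0$ to $u_k$. We apply
Lemma~\ref{arcs} to the $k$ pieces. The denominator is
$\langle \sigma_{u_0} \sigma_{u_k} \rangle_T \geq x^{C(\lambda m + r)}$. For $r$
large enough the numerator, summed over $u_1, \dots, u_k$, is at most
$(C r^{d-1} e^{-cr})^k \leq e^{-k}$. With $r$ now fixed, the probability in
\eqref{H1a} is at most
$$
    C L^d \sum_{m \geq s} e^{-m/b + C\lambda m} \leq L^{d+1} e^{-\lambda s}
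$$
for all small enough $\lambda$.

For \eqref{H1b} there are at most $L^d (CN)^C$ choices for the endpoints and
their new matching. Fix $\delta > 0$. By Lemma~\ref{tubes} there are at most
$e^{C\delta N}$ choices of tubes that contain the arcs. Let $T$ be the union of
these tubes and of the neighbourhoods of the segments $[u_i', v_i']$ required in
\eqref{segment}. The denominator in Lemma~\ref{arcs} is at least
$\prod_i \langle \sigma_{u_i'} \sigma_{v_i'} \rangle_T$. So each term is at most
$e^{-s + C\delta N}$ times a constant that depends on $\delta$. We conclude by
choosing $\delta = \delta(M)$ so small that the product of the two factors
$e^{C\delta N}$ is at most $L^{1/2}$.

For \eqref{H1c}, suppose that $\xi$ and the short contours of $\eta$ form a
component with more than $N$ edges. Adding one edge of $\xi$ or one whole short
contour at a time, we obtain a connected set with more than $N$ and at most $2N$
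edges. It is covered by a walk of length at most $4N$, and thus it lies in one of
at most $L^d e^{4\delta N}$ tubes $T$. Hence $\theta \leq \sum_T \theta_T$, where
$\theta_T(\eta)$ is the probability that $\xi \cap T$ and the contours of $\eta$
contained in $T$ form a component with more than $N$ edges. Freeze all the
contours that are not contained in $T$. They determine $\eta \setminus T$, and
the remaining contours have conditional law $\mu_G$ for some subgraph $G$. By
\eqref{tail}, $\mu(\theta_T \mid \eta \setminus T) \leq C|T| e^{-cN}$. We take
$\delta = c/8$ and $\lambda \leq c/2$. \qed

\section{Block flows from regular contours}\label{flows}

In this section $\Gamma$ is regular, and the arguments are deterministic.

\subsection{Making a corner}

Set $\ell_1 = \lceil \ell / (\kappa\lambda) \rceil$.

\begin{lmm}\label{straight}
If two arcs of $\Gamma$ of length at least $\ell_1$ lie in a common arc of length
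$N$ and share its orientation, then their displacements satisfy
$\tau(\hat y - \hat y') < 1/4$.
\end{lmm}

\pf Let $z$ be the displacement of the large arc, and suppose that
$\tau(\hat y - \hat z) \geq 1/8$. Cut the large arc at the two ends of the arc
with displacement $y$. By \eqref{convex2}, the norms of the displacements of the
at most three parts add up to at least
$\tau(z) + \kappa\lambda\ell_1 \geq \tau(z) + \ell$. Matching the two extremities
together, and each cut point with itself, we get an $\ell$-shortcut. This is
excluded. So $\tau(\hat y - \hat z) < 1/8$, and likewise for $y'$. \qed

\medskip
The deformed contours will only be closed walks, which may repeat edges and have
idle steps. A {\it system} is a finite family of such walks, each with more than
$N$ steps and parametrized by a cyclic time. Its {\it edge set} is the set of the
edges used an odd number of times. The systems that we build will satisfy
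\begin{equation}\label{ballistic}
    \tau(z) \geq \lambda k / 2 - C\ell
    \quad\hbox{for every subwalk with $k \leq 2n$ steps and displacement $z$.}
\end{equation}
In particular subwalks with $n$ steps have a direction. A {\it corner} is a pair
of subwalks with $n$ steps each, in any orientations and with no step in common,
such that the second starts within distance $2\ell$ of the end of the first, and
whose displacements satisfy $\tau(\hat y - \hat z) \geq 1/4$.

\begin{lmm}\label{collision}
Consider a system that satisfies \eqref{ballistic}. Suppose that the positions at
two times $t$ and $t'$ are within distance $2\ell$, and that these times belong
to different walks or are at cyclic distance at least $2n$. Then there is a
corner.
\end{lmm}

\pf The subwalks $[t - n, t]$, $[t, t + n]$ and $[t', t' + n]$ have no step in
common. Let $y_1$, $y_2$ and $y_3$ be their displacements. If none of the pairs
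$(y_1, y_2)$, $(y_1, y_3)$ and $(-y_2, y_3)$ gave a corner, we would have
$$
    2 = \tau(2\hat y_2) \leq \tau(\hat y_2 - \hat y_1) + \tau(\hat y_1 - \hat y_3)
    + \tau(\hat y_3 + \hat y_2) < 3/4 .
$$
\qed

\begin{lmm}\label{rearrange}
Let $\gamma$ be a contour of $\Gamma$. There is a sequence of at most $L^C$
closed walks $\gamma_0, \gamma_1, \dots$, all with the same number of steps, for
which the following holds. Here $\Gamma_j$ is the system obtained from $\Gamma$
by replacing $\gamma$ with $\gamma_j$.
\begin{itemize}
\item[i.] $\gamma_0$ is $\gamma$, possibly with two idle steps inserted. The
    walks $\gamma_j$ and $\gamma_{j+1}$ differ at one time at most, by a
    distance at most $2$. Their edge sets are equal or differ by the boundary of
    a plaquette.
\item[ii.] Each $\gamma_j$ is a concatenation, in some order, of at most two
    single steps and of translates of at most $2d + 4$ arcs that partition
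    $\gamma$. We call these translates its {\em pieces}.
\item[iii.] Each $\Gamma_j$ satisfies \eqref{ballistic}, and the last one has a
    corner.
\end{itemize}
\end{lmm}

\pf We view a walk as a word whose letters are its steps. The exchange of two
consecutive letters is a move as in i. We can turn two consecutive words $UV$
into $VU$ by carrying the letters of $V$ across $U$, one at a time. The
intermediate words are of the form $V_1 U_1 a U_2 V_2$, with $U = U_1 U_2$ and
$V = V_1 a V_2$. So they need only three additional cuts.

Orient $\gamma$, let $m > N$ be its length, and let $z_t$ be its displacement on
$[t, t + n]$. Take a linear form $h \leq \tau$ with $h(\hat z_0) = 1$.

\smallskip\noindent
{\it Case 1: $\tau(\hat z_t - \hat z_0) \geq 1/4$ for some $t$.}
Take the smallest positive such $t$. By Lemma~\ref{straight},
$5n < t < m - 5n$. Let $I = [-n, t + 3n]$. Consider an arc in $I$ with length
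$k \in [\ell_1, n]$ and displacement $y$. It lies in a common arc of length $N$
with some $[s, s + n]$, $0 \leq s < t$. Hence $\tau(\hat y - \hat z_0) < 1/2$ and
$h(y) \geq \tau(y)/2 \geq \lambda k / 2$. Any arc of $I$ can be cut into arcs of
length $n$ and one remainder. So, for every positively oriented arc of $I$ with
length $k$ and displacement $y$,
\begin{equation}\label{directed}
    h(y) \geq \lambda k / 2 - C\ell .
\end{equation}
Now exchange the words $U$ and $V$ of the intervals $[n, t]$ and $[t, t + n]$.
Each intermediate walk has at most six pieces. A subwalk with at most $2n$ steps
is either an arc of $\Gamma$, or a concatenation of a bounded number of
translates of arcs of $I$. In the first case \eqref{ballistic} holds by
regularity, and in the second case it follows from \eqref{directed}. At the end
the intervals $[0, n]$ and $[n, 2n]$ have displacements $z_0$ and $z_t$, and they
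form a corner.

\smallskip
If we are not in Case~1, the same argument gives \eqref{directed} for all the
positively oriented arcs of $\gamma$. Then \eqref{ballistic} is a consequence of
ii. By Lemma~\ref{collision} it only remains to produce a collision.

\smallskip\noindent
{\it Case 2: Case 1 fails and $\Gamma$ has another contour.}
Let $W$ be the word of $\gamma$, and insert two idle steps in front of it. Given
a unit vector $e$, turn these two steps into $e, -e$ and carry $-e$ across $W$.
The steps $-e, e$ are now cyclically consecutive, and we make them idle again.
All these moves satisfy i and ii, and their effect is to translate $\gamma$ by
$e$. After at most $dL$ such translations, $\gamma$ meets another contour.

\smallskip\noindent
{\it Case 3: Case 1 fails and $\gamma$ is the only contour.}
Then $\gamma \in \Omega$, and its displacement $z$ belongs to $2L\Z^d$. We use
the necklace bisection theorem \cite{GW, AW}: a word in $k$ letters, each of
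which occurs an even number of times, can be cut at $k$ places or fewer in such
a way that some of the resulting intervals contain together exactly half of the
occurrences of each letter. We apply it to $W$ with $k = 2d$, ignoring one
occurrence of each letter that occurs an odd number of times. We then bring the
selected intervals to the front by at most $2d + 1$ exchanges of consecutive
words. This uses at most $2d + 4$ pieces at any time. The selected intervals have
a total length $t$ with $|t - m/2| \leq d$, and their total displacement is
within distance $d$ of $z/2 \in L\Z^d$. So the positions of the last walk at
times $0$ and $t$ are within distance $d$ in $\T$, while these times are at
cyclic distance at least $2n$. \qed

\subsection{Weights and congestion}

\begin{lmm}\label{H2}
Hypothesis $(\cH_2)$ holds.
\end{lmm}

\pf Choose a contour $\gamma$ of $\Gamma$ and apply Lemma~\ref{rearrange}. Let
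$\Delta_j$ be the edge set of $\Gamma_j$, and let $j_*$ be the first index for
which $\Gamma_j$ has a corner. Then $\Delta_0 = \Gamma$, property a) holds, and
all the $\Delta_j$ belong to $\Omega$.

\smallskip\noindent{\it From corners to shortcuts.}
Suppose that $\Gamma_j$ has a corner, with displacements $y$ and $z$. Suppose
also that, after the deletion of at most $C\ell$ steps, its two subwalks consist
of $k \leq 4d + 10$ edge-disjoint arcs of $\Delta_j$. List them in order, the
$i$-th going from $u_i$ to $v_i$. They lie in a ball of radius
$n + 2\ell \leq N$, and
$$
    \sum_{i \leq k} \tau(v_i - u_i) \geq \tau(y) + \tau(z) - C\ell, \qquad
    \tau(v_k - u_1) + \sum_{i < k} \tau(u_{i+1} - v_i) \leq \tau(y + z) + C\ell .
$$
By \eqref{convex1} and \eqref{ballistic}, for $M$ large enough these arcs form a
$(\kappa\lambda n / 4)$-shortcut. For $j = 0$ only idle steps have to be deleted.
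Since $\Gamma$ has no $\ell$-shortcut, we conclude that $j_* \geq 1$.

\smallskip\noindent{\it Separation.}
Let $j < j_*$. By Lemma~\ref{collision}, two positions of $\Gamma_j$ within
distance $2\ell$ belong to the same walk, at times less than $2n$ apart. By
\eqref{ballistic} these times are in fact less than $\ell_2$ apart, for some
integer $\ell_2 \leq C\ell$. A move displaces one position by at most $2$.
Therefore, for all $j \leq j_*$,
\begin{equation}\label{separated}
    \begin{array}{c}
    \hbox{two positions of $\Gamma_j$ within distance $\ell$ belong to the same walk,} \\
    \hbox{at times less than $\ell_2$ apart.}
    \end{array}
\end{equation}
In particular the contours of $\Gamma$ other than $\gamma$ are contours of
$\Delta_j$, and $\Delta_j$ agrees with $\Gamma$ within distance $\ell$ of them.

Call a time $t$ of $\gamma_j$ {\it inner} if $[t - \ell_2, t + \ell_2]$ lies in
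a single piece, and let $t^*$ be the corresponding time of $\gamma$. All but
$C\ell$ times are inner. We apply \eqref{separated} to $\Gamma_j$ and to
$\Gamma_0$. For an inner time $t$, all the steps with an endpoint within distance
$\ell$ of $\gamma_j(t)$ belong to the piece of $t$, and the same is true around
$\gamma(t^*)$. Hence
\begin{equation}\label{picture}
    \hbox{$\Delta_j - \gamma_j(t)$ and $\Gamma - \gamma(t^*)$ agree within
    distance $\ell$ of the origin.}
\end{equation}
Moreover the two steps at $t$ use edges that no other step uses, and these edges
follow each other on a contour of $\Delta_j$. So the runs of consecutive inner
times, of which there are at most $2d + 4$, trace edge-disjoint arcs of
$\Delta_j$.

\smallskip\noindent{\it Proof of d).}
Each subwalk of the corner of $\Gamma_{j_*}$ either is an arc of an unchanged
contour or, up to $C\ell$ steps, consists of at most $2d + 5$ parts of such runs.
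By the first step, $\Delta_{j_*}$ has a $(\kappa\lambda n / 4)$-shortcut.

\smallskip\noindent{\it Proof of b).}
By \eqref{separated}, for inner times $t$ and $t'$ we have
$\gamma_j(t) = \gamma_j(t')$ if and only if $\gamma(t^*) = \gamma(t'^*)$. So the
map $\gamma_j(t) \mapsto \gamma(t^*)$, extended by the identity on the other
contours, matches the vertices of $\Delta_j$ with those of $\Gamma$, up to
$C\ell$ vertices on each side. By \eqref{picture} and the choice of $\ell$,
matched vertices give terms in Lemma~\ref{local} that differ by at most $L^{-d}$.
Each unmatched vertex contributes at most $C$. Hence
$|\ln q(\Delta_j) - \ln q(\Gamma)| \leq 1 + C\ell$.

\smallskip\noindent{\it Proof of c).}
Fix $\eta$ and suppose that $\eta \in \cR_{\Delta_j}$ for the pair $(\Gamma, j)$.
The walk $\gamma_j$ is a concatenation of at most $2d + 4$ arcs of $\eta$ and of
at most $C\ell$ other steps. An arc of $\eta$ is determined by its first oriented
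edge and its length. So there are at most $L^C e^{C\ell}$ possibilities for
$\gamma_j$. We recover $\gamma$ from $\gamma_j$ by specifying a bounded number of
cuts, the order of the pieces and a translation, which gives at most $L^C$
choices. The other contours of $\Gamma$ are exactly the long contours of $\eta$
that do not meet $\gamma_j$. Finally $j \leq L^C$. Since $\ell \leq C \ln L$,
property c) follows. \qed

\section{Proof of the main results}\label{final}

\subsection{Proof of Theorem~\ref{main}}

If \eqref{poincare} failed for every $C$, we would have a sequence as in
\eqref{slow}. Lemmas~\ref{H1}, \ref{H2} and \ref{reduction} would then give
$1 = \Var_\mu(f) \to 0$. So \eqref{poincare} holds. The Dirichlet form of
$\mathcal{L}$ is at least $w_{\min} \mathcal{D} / 2$, which gives the bound on
$t_{\rm rel}$. The bound on $t_{\rm mix}$ follows from the standard inequality
$t_{\rm mix} \leq t_{\rm rel} (1 - \ln \min\mu)$ and from
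$\min\mu \geq (x/2)^{|E|}$. \qed

\subsection{Proof of Corollary~\ref{code}}

Write $\partial Q$ for the syndrome created by $Q$, and let $U_{Q,s}$ be the
restriction of $D_{s + \partial Q}^{-1} Q D_s$ to the code space. It is a logical
Pauli operator up to a phase, $U_{Q, s + \partial Q} = U_{Q,s}^{-1}$, and
$$
    Q \bigl( \phi \otimes |s\rangle \bigr)
    = U_{Q,s} \phi \otimes |s + \partial Q\rangle .
$$
Call $s$ {\it bad} if one of its fluxes has a connected component with at least
$L/5$ edges. By \eqref{tail}, $\pi({\rm bad}) \leq e^{-cL}$. If $s$ is not bad,
the components of $s \cup \partial Q$ have fewer than $L$ edges and can be
lifted. Then $D_{s + \partial Q}^{-1} Q D_s$ comes from finite closed surfaces of
the infinite lattice. These are sums of boundaries of cubes, so that $U_{Q,s}$ is
a scalar. This is the observation behind the dressed observables of \cite{AHHH}.

We decompose $\varrho_t$ into blocks indexed by pairs of syndromes $(s, s')$, and
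we first consider $s \neq s'$. If $Q$ changes the energies of $s$ and $s'$ by the
same amount $\varepsilon$, it moves the block at rate $a(\varepsilon)$ to
$(s + \partial Q, s' + \partial Q)$ and multiplies it on each side by a unitary
operator. Otherwise it damps the block at rate at least $\min a$. The sum of the
trace norms of these blocks is thus bounded by the mass of a killed Markov chain,
which conserves $s + s'$ and has initial mass at most $e^{CL^4}$.

Say that $s$ and $s'$ differ at the check $A_e$, the other case being dual. Take
two plaquettes $p \neq p'$ that contain $e$. They share no other edge. If $Z_p$
changes both energies by the same amount, this is no longer so after the move
$Z_{p'}$. The rates are bounded above and below, and only a bounded number of
moves affect the checks of $p$. So the chain is killed within any unit time
interval with probability at least $c$. For $t \geq L^C$ the off-diagonal blocks
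therefore have total trace norm at most $e^{-L}$.

The diagonal blocks evolve among themselves. Write the block $(s, s)$ as
$\pi(s) \sum_V r_V(s) V$, where $V$ runs over the $4^6$ Hermitian logical Pauli
operators. The real functions $r_V$ satisfy $\pi(|r_V|) \leq 1$ at all times. By
detailed balance, $\dot r_V = \mathcal{L}_V r_V$ with
$$
    (\mathcal{L}_V r)(s) = \sum_Q w(s, s + \partial Q)
    \bigl[ \pm r(s + \partial Q) - r(s) \bigr].
$$
Here $w$ is the rate $a(\varepsilon)$ of the move, and the sign is negative when
$V$ anticommutes with $U_{Q,s}$. This requires both $s$ and $s + \partial Q$ to
be bad. The operator $\mathcal{L}_V$ is self-adjoint in $L^2(\pi)$, and we set
$\mathcal{E}_V(r) = -\pi(r \mathcal{L}_V r)$. For $V = I$ it generates two
independent flux dynamics, so that its gap is at least $L^{-C}$ by
Theorem~\ref{main}. The two maximally mixed initial states have no off-diagonal
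block and satisfy $r_V = 0$ for $V \neq I$. This proves the last statement of the
corollary.

For a general $V$ we have $\mathcal{E}_I(|r|) \leq \mathcal{E}_V(r)$ and
$\mathcal{E}_I(r) \leq \mathcal{E}_V(r) + CL^4 \pi(r^2 \mathbf{1}_{\rm bad})$.
Also
$$
    \pi(r^2 \mathbf{1}_{\rm bad})
    \leq 2 \Var_\pi(|r|) + 2 \pi({\rm bad})\, \pi(r^2).
$$
Applying Theorem~\ref{main} to $r$ and to $|r|$, we obtain
$$
    \Var_\pi(r) \leq L^C \mathcal{E}_V(r) + e^{-cL} \pi(r^2).
$$
By the min-max principle, the second eigenvalue of $-\mathcal{L}_V$ is at least
$L^{-C}$. The first one, $\epsilon_V$, is at most
$\mathcal{E}_V(1) \leq e^{-cL}$. By the same inequality its normalized
eigenfunction $\varphi_V$ is, for a suitable sign, within $e^{-cL}$ of $1$ in
$L^2(\pi)$. The initial $L^2(\pi)$ norm of $r_V$ is at most $e^{CL^4}$. So for
$t \geq L^C$ the function $r_V$ is within $e^{-L}$ of
$b_V e^{-\epsilon_V t} \varphi_V$, for some real $b_V$, and $|b_V| \leq 2$
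because $\pi(|r_V|) \leq 1$. After decreasing $c$ we get
$$
    \Bigl\| \varrho_t - \Bigl( \sum_V b_V V \Bigr) \otimes \pi \Bigr\|_1
    \leq \tfrac12 e^{-cL}, \qquad L^C \leq t \leq e^{cL}.
$$
We take for $\psi$ the partial trace of $\varrho_t$ over the syndrome register at
time $t = L^C$. It is a state within $\frac12 e^{-cL}$ of $\sum_V b_V V$, and the
corollary follows. \qed

\end{document}
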